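# Validity of Whitham's modulation equations for anharmonic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Whitham's equations describe slowly modulated wave trains of order-one amplitude in nonlinear lattices. The approximation holds for prepared data, as long as the Whitham solution stays smooth, strictly hyperbolic and among linearly stable waves. No integrability, gauge symmetry, analyticity or coercive energy is needed. We verify the hypotheses on an open set of waves for every anharmonic Fermi–Pasta–Ulam potential that is convex somewhere, and at arbitrary amplitude for two classes of lattices. For modulated binary oscillations the data need no preparation. Conversely, spectral instability rules out any approximation theorem that tolerates polynomially small errors in the data.

## 1. Introduction

Giannoulis [1] justified macroscopic equations on the scale $\tau=\varepsilon t$, $y=\varepsilon j$ for pulses of amplitude $O(\varepsilon)$ in the lattices

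$$\ddot x_j=\sum_\alpha V_\alpha'(x_{j+\alpha}-x_j)-W'(x_j),\qquad j\in\mathbb Z^d,\quad V_\alpha(x)=V_{-\alpha}(-x).\tag{1}$$

He names three restrictions of his theory: scalar displacements, a stabilizing on-site potential, and small amplitude.

At amplitude of order one, the expected macroscopic description is Whitham's [2]. The central example is the Fermi–Pasta–Ulam (FPU) chain

$$\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=\Phi'(r_j)-\Phi'(r_{j-1}).\tag{2}$$

Its Whitham system consists of conservation laws for wave number, strain, momentum and energy [3, 4]. Dreyer, Herrmann and Mielke conjectured that this system is valid while it is strictly hyperbolic and the waves are linearly stable ([4]; see also [5]).

**Previous results.**

- The conjecture was proved for the harmonic chain and for hard spheres in [4], and tested numerically in [6]. Integrability gives continuum limits for the Toda chain [7].
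- For general chains, Kabil and Rodrigues [8] validated Whitham's system at the spectral level, for waves commensurate with the lattice.
- For dispersive PDEs, error estimates are known for plane waves that a gauge symmetry reduces to constants, in analytic classes [9, 10] and in Sobolev spaces [11]. Lebeau [12] constructed large oscillating solutions of a nonlinear wave equation in an analytic class.
- There is an extensive theory for dissipative PDEs [13, 14].
- Bukieda and de Rijk [15] recently proved nonlinear stability of a single KdV cnoidal wave under localized perturbations. Their method needs a conserved energy with semidefinite Hessian.

To my knowledge, no nonlinear justification at order-one amplitude was known for a non-integrable lattice (1) or (2).

**What is new.** Theorem 1 proves the conjecture for prepared data, with linear stability in the precise sense (H3) below. It covers general finite-range chains, and finite-range pinned lattices in every dimension, including vector-valued ones. Theorem 2 verifies the hypotheses. Corollary 3 removes the preparation for a natural class of data. Theorem 4 shows that spectral stability is necessary. I do not treat uncorrected data with a general initial wave number, several large phases, or times after shock formation.

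**Method.** The linearization about a wave train is in general quasi-periodic in space, and it has a Jordan block. But since the frequency $\omega$ is nonzero, its Floquet spectrum is compact modulo one translation. This yields finitely many almost local coordinates in which the linear flow is unitary. They depend smoothly on the wave number, rational or not, and so they survive modulation. The phase-modulation ansatz is borrowed from [13], and the rescaling of the Jordan block from [8, 14]. The symbol algebra is the rotation algebra familiar from Aubry duality.

## 2. Setting and results

Fix a finite set $\Lambda\subset\mathbb Z^d$. For a smooth function $o$ on $(\mathbb R^n)^\Lambda$, a sequence $z$, and a function $Z$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$, write

$$o[z]_j=o\big((z_{j+\alpha})_{\alpha\in\Lambda}\big),\qquad o_k(Z)(\theta)=o\big((Z(\theta+k\cdot\alpha))_{\alpha\in\Lambda}\big).$$

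The mean over $\mathbb T$ is $\langle\cdot\rangle$, the $\ell^2$ norm is $\|\cdot\|$, and $\nabla_\nu$ is the forward difference in direction $\nu$.

We consider a smooth system with $q$ local conservation laws:

$$\dot z=F[z],\qquad \frac{d}{dt}h[z]+\sum_{\nu=1}^d\nabla_\nu g^\nu[z]=0\quad\text{for all solutions},\tag{3}$$

where $h$ and $g^\nu$ take values in $\mathbb R^q$. For (2), $q=3$ and $h=(r,p,\frac12p^2+\Phi(r))$. For (1) with finite range, $q=1$ and $h$ is the energy.

A *wave train* is a solution $z_j=Z(k\cdot j+\omega t)$ with $\omega\ne0$ and $Y:=\partial_\theta Z\not\equiv0$. Thus $\omega Y=F_k(Z)$. Put $J_\alpha=(\partial F/\partial z_\alpha)_k(Z)$. Then $e^{\lambda t+i\xi\cdot j}u(k\cdot j+\omega t)$ solves the linearized equation exactly when $L(\xi)u=\lambda u$, where

$$L(\xi)u=-\omega\partial_\theta u+\sum_\alpha e^{i\xi\cdot\alpha}J_\alpha\,u(\cdot+k\cdot\alpha),\qquad\xi\in\mathbb T^d.$$

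On $L^2(\mathbb T)$ this is a bounded perturbation of $-\omega\partial_\theta$, so it has compact resolvent. Moreover,

$$L(\xi+mk)\,e^{-im\theta}=e^{-im\theta}\big(L(\xi)+im\omega\big),\qquad m\in\mathbb Z.\tag{4}$$

Since $L(0)Y=0$, the points $(\xi,\lambda)=(mk,im\omega)$ always belong to the spectrum. We call them *trivial*.

Let $Z(P;\theta)$, $\omega(P)$ be a smooth family of wave trains, parametrized by $P=(k,a)$ in an open set $\mathcal P\subset\mathbb R^{d+q}$, where $a=\langle h_k(Z)\rangle$. Put $f^\nu(P)=\langle g^\nu_k(Z)\rangle$. *Whitham's system* is

$$\partial_\tau\Theta=\omega(P),\qquad \partial_\tau a+\operatorname{div}_y f(P)=0,\qquad P=(\partial_y\Theta,a).\tag{5}$$

We use the following hypotheses, for all $P\in\mathcal P$.

**(H1) Nondegeneracy.** The eigenvalue $0$ of $L(0)$ has algebraic multiplicity $q+1$.

**(H2) Strict hyperbolicity.** For every unit vector $\eta$, the matrix

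$$\mathcal A(P,\eta)=\begin{pmatrix}\eta\cdot\partial_k\omega&\partial_a\omega\\-\eta\cdot\partial_k(\eta\cdot f)&-\partial_a(\eta\cdot f)\end{pmatrix}$$

has $q+1$ distinct real eigenvalues.

**(H3) Linear stability.** Near each nontrivial spectral point, the total eigenspace of the nearby eigenvalues has a basis, smooth in $(P,\xi)$, in which $L$ is skew-Hermitian.

Hypothesis (H3) implies that the spectrum is imaginary. It holds whenever all nontrivial eigenvalues are simple and imaginary.

Let $\mathcal H$ be the space of smooth functions of $(\tau,y)$, or of $(\tau,y,\theta)$, whose derivatives of every order $\ge0$ belong to $C([0,T];L^2)$. A solution of (5) on $[0,T]\times\mathbb R^d$ is *admissible* if $P$ ranges in a compact set $K\subset\mathcal P$ and $\partial_{\tau,y}P\in\mathcal H$. Neither $T$ nor the variation of $P$ has to be small.

Section 4 constructs correctors $Z_m,\Theta_m$, independent of $\varepsilon$, by solving linear equations. Set

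$$\mathbf Z=Z(P;\theta)+\sum_{m=1}^N\varepsilon^mZ_m(\tau,y,\theta),\qquad \mathbf\Theta=\Theta+\sum_{m=1}^N\varepsilon^m\Theta_m(\tau,y),$$

and $z_j^\varepsilon(t)=\mathbf Z(\tau,y,\mathbf\Theta/\varepsilon)$. In lattice expressions, $(\tau,y)$ always means $(\varepsilon t,\varepsilon j)$.

**Theorem 1 (validity).** *Let $d=1$ or $q=1$, and assume (H1)–(H3). Take an admissible solution on $[0,T]$, and let $1<\beta\le N-d/2$. For every $c>0$ there are $C,\varepsilon_0>0$ such that the following holds for $\varepsilon<\varepsilon_0$.*

*If $\|z(0)-z^\varepsilon(0)\|\le c\varepsilon^\beta$, then the solution of (3) exists for $0\le t\le T/\varepsilon$, and*

$$z_j=\mathbf Z(\tau,y,\mathbf\Theta/\varepsilon+\psi_j)+w_j,\qquad \|w\|+\|\nabla\psi\|+\varepsilon\|\psi\|\le C\varepsilon^\beta.\tag{6}$$

*In particular,*

$$\sup_{j,\ t\le T/\varepsilon}\big|z_j(t)-Z(P;\Theta/\varepsilon+\Theta_1)\big|\le C\varepsilon^{\min(1,\beta-1/2)}.\tag{7}$$

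*Every local observable $o[z]$, viewed as a function of $(\tau,y)$, converges weakly to its wave average $\langle o_k(Z)\rangle$ at $P(\tau,y)$.*

The range of $\beta$ is the same as in the small-amplitude theorem of [1]. For chains one may take $N=2$ and $\beta=3/2$. The data then need only their first-order correction, and the error in (7) is $O(\varepsilon)$. For symmetric FPU waves one can take $\Theta_1=0$; see the end of Section 4.

The *binary oscillation* of (2) with mean strain $r$ and amplitude $A$ is

$$r_j=r+(-1)^j\rho,\qquad p_j=-\tfrac12(-1)^j\dot\rho,\qquad \ddot\rho=-2\big(\Phi'(r+\rho)-\Phi'(r-\rho)\big),\tag{8}$$

where $\rho$ oscillates between $\pm A$. It is a wave train with $k=\pi$.

**Theorem 2 (stable waves).** *Each of the following wave trains belongs to a family satisfying (H1)–(H3).*

*(a) The binary oscillation with any sufficiently small fixed $A>0$, provided $\Phi''(r)>0$ and $(1/\Phi'')''(r)>0$. Such an $r$ exists for every non-quadratic $\Phi\in C^\infty(\mathbb R)$ with $\Phi''>0$ somewhere.*

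*(b) The binary oscillation with $r=0$ and any $A>0$, provided $\Phi$ is even, $\Phi''>0$ on $[-A,A]$, and $x\Phi''(x)<\Phi'(x)$ on $(0,A]$.*

*(c) A uniform oscillation $x_j=X(t)$ of (1), of any amplitude and in any dimension, whose period has negative derivative with respect to the energy. Here we assume that $s(\xi)=\sum_\alpha V_\alpha''(0)(1-\cos\xi\cdot\alpha)$ satisfies $c|\xi|^2\le s(\xi)\le s_0$ on $[-\pi,\pi]^d$ for some $c>0$, where $s_0>0$ depends only on $W$ and $X$.*

Part (a) applies to the $\alpha$-FPU and Toda chains at $r=0$. Part (b) applies to $\Phi=\sqrt{1+r^2}$ for all $A$. Part (c) applies to every orbit of $W=x^2/2+x^4/4$.

**Corollary 3 (data without correctors).** *Take a family from Theorem 2, with $k_*=\pi$ in (a), (b) and $k_*=0$ in (c). Take an admissible solution with $\Theta(0,y)=k_*\cdot y$, and a smooth $\theta^0$ with $\partial_y\theta^0\in H^\infty$. Then the solution with*

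$$z_j(0)=Z\big(k_*,a(0,\varepsilon j);\,k_*\cdot j+\theta^0(\varepsilon j)\big)$$

*satisfies (7) with error $O(\varepsilon)$, for a suitable $\Theta_1$.*

These data are the slowly varying two-periodic states of (2), or slowly varying states of (1), within the stable family. The wave number is free to vary at later times.

**Theorem 4 (necessity of spectral stability).** *Take any smooth family, an admissible solution, and a smooth $\Theta_1$. Suppose that for the wave $P(0,y_0)$ some $L(\xi)$ has an eigenvalue with positive real part. Then for all $\beta,\sigma>0$ there is $C$ with the following property. For small $\varepsilon$, within $\ell^2$ distance $\varepsilon^\beta$ of any bounded initial datum there is a datum whose solution violates*

$$\sup_{j,\ t\le C\log(1/\varepsilon)}\big|z_j(t)-Z(P;\Theta/\varepsilon+\Theta_1)\big|\le\varepsilon^\sigma.$$

## 3. The spectrum near the origin

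For each $s$, the operator $L(\xi):H^{s+1}\to H^s$ is norm continuous in $(P,\xi)$. Each derivative in $P$ costs at most one more derivative in $\theta$. By the resolvent identity, the resolvents of $L$ and $L^*$ preserve smooth families in $C^\infty(\mathbb T)$. Hence Riesz projections have kernels that are smooth in all variables. A *smooth functional* will mean $u\mapsto\langle\varphi(P,\xi,\cdot)u\rangle$ with $\varphi$ smooth.

Differentiating the profile equation gives

$$L(0)\partial_aZ=Y\partial_a\omega,\qquad L(0)\partial_kZ+(\partial_kF_k)(Z)=Y\partial_k\omega.\tag{9}$$

Define

$$\mathsf h(\xi)u=\Big\langle\sum_\alpha e^{i\xi\cdot\alpha}(\partial h/\partial z_\alpha)_k(Z)\,u(\cdot+k\cdot\alpha)\Big\rangle,$$

and define $\mathsf g^\nu(\xi)$ likewise. Linearize the conservation laws about $Z(\theta+k\cdot j+\omega t)$, insert the solution $e^{i\xi\cdot j}(e^{tL(\xi)}u)(\theta+k\cdot j+\omega t)$, and average in $\theta$. This gives

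$$\mathsf h(\xi)L(\xi)=-\sum_\nu(e^{i\xi_\nu}-1)\mathsf g^\nu(\xi).\tag{10}$$

Write $\mathsf h=\mathsf h(0)$. Then $\mathsf hL(0)=0$, $\mathsf hY=0$ and $\mathsf h\,\partial_aZ=I$. Under (H1), the functions $Y,\partial_{a_1}Z,\dots,\partial_{a_q}Z$ therefore form a basis of the generalized kernel of $L(0)$. On the complementary spectral subspace, $L(0)$ is invertible and $\mathsf h$ vanishes. Consequently,

$$\mathsf hS=0\quad\Longrightarrow\quad S=L(0)U-bY,\tag{11}$$

where the function $U$ and the scalar $b$ are linear in $S$ and smooth in $P$.

Fix a compact set $K\subset\mathcal P$. Choose $\delta>0$ and $0<\delta'<\frac14\min_K|\omega|$ so that, for $P$ near $K$ and $|\xi|<\delta$, the disc $|\lambda|\le2\delta'$ contains exactly $q+1$ eigenvalues, all with $|\lambda|<\delta'$. Let $\Pi$ be their Riesz projection. After shrinking $\delta$, a basis of its range is

$$e_0=\Pi(Y+i\xi\cdot\partial_kZ),\qquad e_l=\Pi\,\partial_{a_l}Z\quad(1\le l\le q).$$

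Let $\phi=(\phi_0,\dots,\phi_q)^T$ be the dual functionals. Then $\Pi=e\phi$, $Le=eM^c$ and $\phi L=M^c\phi$ for a smooth matrix $M^c(P,\xi)$.

**Lemma 5.** *Assume (H1), and put $\Sigma_s=\operatorname{diag}(is,I_q)$. Uniformly for $P$ near $K$ and $|\eta|=1$,*

$$\Sigma_sM^c(P,s\eta)\Sigma_s^{-1}=is\big(\mathcal A(P,\eta)+O(s)\big).$$

*Proof.* By (9),

$$(L(\xi)-i\xi\cdot\partial_k\omega)(Y+i\xi\cdot\partial_kZ)=O(|\xi|^2).$$

Applying $\Pi$ gives $M^c_{00}=i\xi\cdot\partial_k\omega+O(|\xi|^2)$ and $M^c_{l0}=O(|\xi|^2)$ for $l\ge1$. Applying $1-\Pi$ gives $e_0=Y+i\xi\cdot\partial_kZ+O(|\xi|^2)$. Also by (9), $M^c_{0l}=\partial_{a_l}\omega+O(|\xi|)$ and $M^c_{l'l}=O(|\xi|)$ for $l,l'\ge1$.

Since $\langle h_k(Z)\rangle=a$, the chain rule gives

$$\mathsf h(\xi)e_0=O(|\xi|^2),\qquad \mathsf g^\nu(\xi)e_0=i\xi\cdot\partial_kf^\nu+O(|\xi|^2),$$

$$\mathsf h(\xi)(e_1,\dots,e_q)=I+O(|\xi|),\qquad \mathsf g^\nu(\xi)e_l=\partial_{a_l}f^\nu+O(|\xi|).$$

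Now apply (10) to $e_0$ and to $e_l$. The lower left block of $M^c$ is $\xi\cdot\partial_k(\xi\cdot f)+O(|\xi|^3)$, and the lower right block is $-i\partial_a(\xi\cdot f)+O(|\xi|^2)$. ∎

**Lemma 6.** *Under the hypotheses of Theorem 1, and for small $\delta$, there are a column $\gamma$ of smooth linear combinations of the $\phi_l$ and a smooth skew-Hermitian matrix $M^\gamma$ such that:*

1. *$\gamma L=M^\gamma\gamma$;*
2. *$\gamma Y=0$ at $\xi=0$;*
3. *each of $\xi_\nu\phi_0,\phi_1,\dots,\phi_q$ is a smooth linear combination of the entries of $\gamma$.*

*Proof.* Let $d=1$. By Lemma 5, $\Sigma_\xi M^c\Sigma_\xi^{-1}=i\xi\widetilde{\mathcal A}(P,\xi)$ with $\widetilde{\mathcal A}$ smooth. Its eigenvalues $c_l$ are distinct by (H2) and real by (H3), so its eigenprojections $\pi_l$ are smooth. Let $\gamma$ consist of the blocks $\pi_l\Sigma_\xi\phi$, and let $M^\gamma$ act on block $l$ as $i\xi c_l$. The blocks sum to $(i\xi\phi_0,\phi_1,\dots,\phi_q)^T$, which proves the claims.

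Let $q=1$ and $d\ge2$. Then $\partial_a\omega\ne0$. Otherwise the two eigenvalues of $\mathcal A$ would be linear in $\eta$ and would coincide for some unit $\eta$.

Put $i\mu=\frac12\operatorname{tr}M^c$ and $D=\det(M^c-i\mu)$. Both $\mu$ and $D$ are real by (H3). By Lemma 5 and (H2), $D$ has a nondegenerate minimum $0$ at $\xi=0$. Thus $D=\sum_\nu\kappa_\nu^2$, where $\kappa=R(P,\xi)\xi$ with $R$ real, smooth and invertible. Set

$$\gamma_0=(M^c_{00}-i\mu)\phi_0+M^c_{01}\phi_1,\qquad\gamma_\nu=\kappa_\nu\phi_0.$$

Since $(M^c-i\mu)^2=-D$, we have

$$\gamma_0L=i\mu\gamma_0-\sum_\nu\kappa_\nu\gamma_\nu,\qquad\gamma_\nu L=i\mu\gamma_\nu+\kappa_\nu\gamma_0.$$

This system is skew-Hermitian. Claim 2 is immediate, and claim 3 follows from $M^c_{01}\ne0$. ∎

## 4. The correctors

Define the shifts and the residual by

$$\mathsf S_\alpha u(\tau,y,\theta)=u\Big(\tau,y+\varepsilon\alpha,\theta+\int_0^1\alpha\cdot\partial_y\mathbf\Theta(\tau,y+s\varepsilon\alpha)\,ds\Big),$$

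$$\mathcal R=\varepsilon\partial_\tau\mathbf Z+\partial_\tau\mathbf\Theta\,\partial_\theta\mathbf Z-F\big((\mathsf S_\alpha\mathbf Z)_\alpha\big).$$

For any constant $\theta_0$, the sequence $\mathbf Z(\tau,y,\mathbf\Theta/\varepsilon+\theta_0)$ solves $\dot z=F[z]+\mathcal R$. Let $\mathcal R_m$ be the coefficient of $\varepsilon^m$ in $\mathcal R$.

**Lemma 7.** *Under the hypotheses of Theorem 1 there are correctors with $Z_m,\partial_{\tau,y}\Theta_m\in\mathcal H$, and $\Theta_m\in\mathcal H$ for $m\ge2$, such that*

$$\Big\|\sup_\theta|\mathcal R(\tau,\varepsilon j,\theta)|\Big\|\le C\varepsilon^{N+1-d/2}.\tag{12}$$

*They have the form $Z_m=\partial_PZ\,P_m+U_m$, where $P_m=(\partial_y\Theta_m,a_m)$ and $U_m$ depends only on earlier correctors. The values at $\tau=0$ of $a_m$, of $\partial_y\Theta_1$, and of $\Theta_m$ for $m\ge2$ may be prescribed in $H^\infty$.*

*Proof.* Put $\mathbf h=h((\mathsf S_\alpha\mathbf Z)_\alpha)$, and define $\mathbf g^\nu$ likewise. Averaging the conservation laws over $\theta_0$ gives

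$$\varepsilon\partial_\tau\langle\mathbf h\rangle+\sum_\nu\big(\langle\mathbf g^\nu\rangle(y+\varepsilon\mathbf e_\nu)-\langle\mathbf g^\nu\rangle(y)\big)=\Big\langle\sum_\alpha\frac{\partial h}{\partial z_\alpha}\,\mathsf S_\alpha\mathcal R\Big\rangle.\tag{13}$$

If $\mathcal R_0=\dots=\mathcal R_m=0$, the coefficient of $\varepsilon^{m+1}$ on the right is $\mathsf h\mathcal R_{m+1}$.

We arrange inductively that $\mathcal R_0=\dots=\mathcal R_m=0$ and $\mathsf h\mathcal R_{m+1}=0$. For $m=0$ this follows from the profile equation, (5) and (13).

For $m\ge1$, the stated form of $Z_m$ and (9) give

$$\mathcal R_m=-L(0)U_m+(\partial_\tau\Theta_m-\partial_P\omega\,P_m)Y+S_m,$$

where $S_m$ depends only on earlier terms. Each term of $S_m$ contains a derivative of $P$, an earlier $Z_l$, or a derivative of an earlier $Z_l$ or $\Theta_l$, with $l\ge1$. Hence $S_m\in\mathcal H$.

By induction $\mathsf hS_m=0$, so (11) gives $S_m=L(0)U_m-b_mY$ with $U_m,b_m\in\mathcal H$. By (13), the conditions $\mathcal R_m=0$ and $\mathsf h\mathcal R_{m+1}=0$ become

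$$\partial_\tau\Theta_m-\partial_P\omega\,P_m=b_m,\qquad\partial_\tau a_m+\operatorname{div}_y(\partial_Pf\,P_m)=b'_m,$$

with a known $b'_m\in\mathcal H$.

For $d=1$, differentiating the first equation in $y$ gives a linear strictly hyperbolic system for $P_m$. We then recover $\Theta_m$ by integration in $\tau$. For $q=1$ and $d\ge2$, we eliminate $a_m$ using $\partial_a\omega\ne0$. This leaves a second-order equation for $\Theta_m-\Theta_m(0)$ with characteristic polynomial $\det(c-\mathcal A(P,\eta))$, which is strictly hyperbolic. In both cases the standard linear theory gives a solution in $\mathcal H$ on all of $[0,T]$.

By Taylor's formula, $|\mathcal R|$ is at most $C\varepsilon^{N+1}$ times a finite sum of local suprema of functions in $\mathcal H$. Sobolev's inequality on unit cubes gives (12). ∎

**Symmetric FPU waves.** Suppose $Z=(R,V)$, with $V(\theta)$ and $R(\theta-k/2)$ even. Take $\mathbf\Theta=\Theta$ and write $\mathbf Z=(\mathsf S_{1/2}\widetilde R,\widetilde V)$. Up to applying $\mathsf S_{1/2}$ to its first component, the residual is

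$$(\varepsilon\partial_\tau+\omega\partial_\theta)(\widetilde R,\widetilde V)-(\mathsf S_{1/2}-\mathsf S_{-1/2})(\widetilde V,\Phi'(\widetilde R)).$$

It is odd under $(\varepsilon,\theta)\mapsto(-\varepsilon,-\theta)$ when $(\widetilde R,\widetilde V)$ is even. In these variables $S_1$ is even in $\theta$, $Y$ is odd, and $L(0)$ reverses parity. So (11) gives $S_1=L(0)U$ with $U$ odd.

With $U$ as first corrector, $\mathcal R_1=0$ and $\mathcal R_2$ is odd. Then $\mathsf h\mathcal R_2=0$, because $\mathsf h$ pairs with even functions. The induction therefore continues from $m=2$, with $\Theta_1=0$.

## 5. Floquet coordinates

A *symbol* is a family $A=(A_\alpha(P,\theta))_{\alpha\in\mathbb Z^d}$ of smooth matrix functions, defined for $P$ near $K$, which together with all their derivatives decay faster than any power of $|\alpha|$. Examples are $J$, the difference $\nabla_\nu$, and any function of $(P,\theta)$ placed at $\alpha=0$. Define

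$$(A\#B)_\alpha(\theta)=\sum_{\alpha'}A_{\alpha'}(\theta)B_{\alpha-\alpha'}(\theta+k\cdot\alpha'),\qquad\mathcal DA=\omega\partial_\theta A+A\#J.$$

These are again symbols, since derivatives in $k$ cost only powers of $\alpha'$.

A symbol defines bounded operators on $L^2(\mathbb T)$, and smooth functionals, by

$$A(\xi)u=\sum_\alpha e^{i\xi\cdot\alpha}A_\alpha\,u(\cdot+k\cdot\alpha),\qquad\widehat A(\xi)u=\langle A(\xi)u\rangle.$$

The kernel of $\widehat A$ is $\sum_\alpha e^{i\xi\cdot\alpha}A_\alpha(\theta-k\cdot\alpha)$. By Fourier expansion in $\xi$, we may therefore specify a symbol uniquely by prescribing either the smooth functional $\widehat A(\xi)$ or the smooth function $A(\xi)1$.

Direct computation gives $(A\#B)(\xi)=A(\xi)B(\xi)$ and

$$(\mathcal DA)(\xi)u=\omega\partial_\theta\big(A(\xi)u\big)+A(\xi)L(\xi)u.\tag{14}$$

Thus $\widehat{\mathcal DA}=\widehat AL$. If $M$ is independent of $\theta$, we identify it with the matrix $\sum_\alpha M_\alpha e^{i\xi\cdot\alpha}$, and then $\widehat{M\#A}=M\widehat A$.

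Finally, $A(\xi)e^{im\theta}=e^{im\theta}A(\xi+mk)$. Expanding $B(\xi)u$ in a Fourier series gives

$$(C\#B)(\xi)u=\sum_{m\in\mathbb Z}e^{im\theta}\,\big(C(\xi+mk)1\big)\ \widehat B(\xi+mk)(e^{-im\theta}u).\tag{15}$$

**Lemma 8.** *The generalized eigenvectors of $L(\xi)$ span a dense subspace of $L^2(\mathbb T)$.*

*Proof.* Fix $P$. The resolvent is uniformly bounded for large $|\operatorname{Re}\lambda|$. For each $\xi$, some line $\operatorname{Im}\lambda=c\in[0,1]$ misses the spectrum. By compactness of $\mathbb T^d$, these lines can be chosen with a resolvent bound independent of $\xi$. By (4), each $L(\xi)$ then has the same bound on a horizontal line within distance $1$ of $im\omega$, for every $m$.

So there are rectangles around $0$, with inradius and perimeter comparable to $m\to\infty$, on whose boundaries the resolvent is uniformly bounded. For smooth $u$, integrate

$$(\lambda-L)^{-1}u=\lambda^{-1}u+\lambda^{-2}Lu+\lambda^{-2}(\lambda-L)^{-1}L^2u$$

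over these boundaries. The corresponding Riesz projections of $u$ equal $u+O(1/m)$. ∎

The next proposition is the main step.

**Proposition 9.** *Under the hypotheses of Theorem 1 there are symbols $B,C,D_\nu$, a real row symbol $B^0$, and a smooth skew-Hermitian matrix $M(P,\xi)$ such that*

$$B(0)Y=0,\qquad B^0(0)Y=1,\tag{16}$$

$$\mathcal DB=M\#B,\tag{17}$$

$$I=Y\#B^0+C\#B,\qquad\nabla_\nu\#B^0=D_\nu\#B.\tag{18}$$

Here $B^0$ extracts the phase of a perturbation. The coordinates $B$ evolve unitarily, and they control both the phase gradient and the rest of the perturbation.

*Proof.* **A partition of the spectrum.** Let $\chi(\xi)$ be a real even cutoff, supported in $|\xi|<\delta$ and equal to $1$ near $0$. Let $\zeta(\mu)$ be a cutoff supported in $|\mu|<2\delta'$ and equal to $1$ for $|\mu|\le\delta'$. Put

$$\mathsf T(P,\xi,\mu)=(P,\xi+k,\mu+\omega).$$

Since $\omega\ne0$, the powers of $\mathsf T$ act properly. Over a compact neighbourhood of $K$, the quotient is compact. The function $1-\sum_m(\chi\zeta)\circ\mathsf T^m$ is invariant and vanishes near the trivial points. A partition of unity therefore gives finitely many smooth functions $\chi_\iota$ with

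$$\sum_m\Big(\chi\zeta+\sum_\iota\chi_\iota\Big)\circ\mathsf T^m=1\qquad\text{for }P\text{ near }K.\tag{19}$$

We take each $\chi_\iota$ compactly supported in a box $O_\iota\times I_\iota$ that contains no trivial point. We choose the boxes so that, for $(P,\xi)\in O_\iota$, the spectrum in $iI_\iota$ is either empty or one group as in (H3). For such a group let $e^\iota$, $\phi^\iota$ and $M^\iota$ be the basis, the dual functionals and the skew-Hermitian matrix. Empty boxes contribute nothing below.

**A resolution of the identity.** Take $\widetilde\chi_\iota\in C_c^\infty(O_\iota)$ with $\widetilde\chi_\iota\chi_\iota=\chi_\iota$. Take a cutoff $\widetilde\chi$ supported in $|\xi|<\delta$ with $\widetilde\chi\chi=\chi$. Define symbols by

$$\widehat{B^\iota}=\widetilde\chi_\iota\phi^\iota,\qquad C^\iota(\xi)1=e^\iota\chi_\iota(P,\xi,-iM^\iota),$$

$$\widehat{B^c}=\chi\phi,\qquad C^c(\xi)1=\widetilde\chi e.$$

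The matrix function $\chi_\iota(P,\xi,-iM^\iota)$ is smooth, by Fourier inversion in its last argument.

Let $u$ be a generalized eigenvector of $L(\xi)$ with eigenvalue $i\mu$. By (4), $e^{-im\theta}u$ is a generalized eigenvector of $L(\xi+mk)$ with eigenvalue $i(\mu+m\omega)$. Hence (15) gives

$$(C^\iota\#B^\iota)(\xi)u=\sum_m\chi_\iota\big(\mathsf T^m(P,\xi,\mu)\big)\,u.$$

The same formula holds for $C^c\#B^c$, with $\chi\zeta$ in place of $\chi_\iota$. By (19) and Lemma 8,

$$I=C^c\#B^c+\sum_\iota C^\iota\#B^\iota.\tag{20}$$

**The coordinates.** Let $B^0$ be the first row of $B^c$. It is real, because replacing $\xi$ by $-\xi$ conjugates $L$ and $e$. Let $B$ stack all the $B^\iota$ and the symbol with functional $\chi\gamma$.

Let $M$ be block diagonal with blocks $M^\iota$ and $M^\gamma$, each multiplied by a real cutoff equal to $1$ on the support of the corresponding functional. Then $\widehat BL=M\widehat B$, which is (17).

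The $m$-th Fourier coefficient of $A(0)Y$ is $\widehat A(mk)(e^{-im\theta}Y)$. The function $e^{-im\theta}Y$ is an eigenvector at a trivial point. It is annihilated by every $\widehat{B^\iota}$, and by $\chi\phi$ unless $m=0$. At $\xi=0$ we have $\gamma Y=0$ and $\phi_0Y=1$. This proves (16).

By Lemma 6, the symbols $\nabla_\nu\#B^0$ and the last $q$ rows of $B^c$ are left multiples of $B$. The first column $C^0$ of $C^c$ satisfies $\sum_\alpha C^0_\alpha=e_0|_{\xi=0}=Y$. Summation by parts gives

$$C^0=Y+\sum_\nu C^{0,\nu}\#\nabla_\nu$$

with symbols $C^{0,\nu}$. Substituting into (20) proves (18). ∎

## 6. Proof of Theorem 1

Write $\mathbf u=(w,\psi)$ and $\|\mathbf u\|_E=\|w\|+\|\nabla\psi\|$.

**Step 1: algebra.** Put $E=(I,Y)$, $E_0=(0,1)$ and $\Gamma=(\mathcal DB^0)\#E$. Define

$$G=\begin{pmatrix}J\#E-\omega\partial_\theta E-Y\#\Gamma\\ \Gamma\end{pmatrix},\qquad\mathbf B=\begin{pmatrix}B\#E\\B^0\#E-E_0\end{pmatrix},\qquad\mathbf M=\begin{pmatrix}M&0\\0&0\end{pmatrix}.$$

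Then $\omega\partial_\theta E+E\#G=J\#E$ and $E_0\#G=\Gamma$. Together with (17), this yields

$$\omega\partial_\theta\mathbf B+\mathbf B\#G=\mathbf M\#\mathbf B.\tag{21}$$

By (18),

$$(I,0)=(C,Y)\#\mathbf B,\qquad(0,\nabla_\nu)=(D_\nu,-\nabla_\nu)\#\mathbf B.\tag{22}$$

Call a symbol *balanced* if the coefficients of its last column sum to zero. By (16), (14) and $L(0)Y=0$, the symbols $\mathbf B$, $\Gamma$ and $G$ are balanced. Left multiples and $\theta$-derivatives of balanced symbols are balanced.

**Step 2: quantization.** Write $P_j=P(\varepsilon t,\varepsilon j)$. Given real phases $\vartheta_j(t)$, set

$$(\operatorname{Op}(A)u)_j=\sum_\alpha A_\alpha(P_j,\vartheta_j)u_{j+\alpha}.$$

This operator is bounded on $\ell^2$, uniformly in the phases. If $A$ is balanced, we may replace $\psi_{j+\alpha}$ by $\psi_{j+\alpha}-\psi_j$. Since $\|\psi_{\cdot+\alpha}-\psi\|\le C|\alpha|\|\nabla\psi\|$, we get $\|\operatorname{Op}(A)\mathbf u\|\le C\|\mathbf u\|_E$.

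Suppose now that

$$|\nabla\vartheta_j-k(P_j)|+|\dot\vartheta_j-\omega(P_j)|\le C_0\varepsilon.\tag{23}$$

Then $|P_{j+\alpha}-P_j|\le C\varepsilon|\alpha|$ and $|\vartheta_{j+\alpha}-\vartheta_j-k(P_j)\cdot\alpha|\le C\varepsilon|\alpha|^2$. By the mean value theorem, the $(j,j+\alpha)$ entries of

$$\operatorname{Op}(A')\operatorname{Op}(A)-\operatorname{Op}(A'\#A),\qquad\tfrac{d}{dt}\operatorname{Op}(A)-\operatorname{Op}(\omega\partial_\theta A),\qquad\operatorname{Op}(\mathbf M)+\operatorname{Op}(\mathbf M)^*\tag{24}$$

are $O(\varepsilon(1+|\alpha|)^{-s})$ for every $s$. All three operators thus have norm $O(\varepsilon)$.

If $A$ is balanced, the first two operators annihilate the constant sequence $(0,1)$ exactly. Applied to $\mathbf u$, they therefore give $O(\varepsilon\|\mathbf u\|_E)$ in $\ell^2$. No bound on $\psi$ itself is needed.

Put $b=\operatorname{Op}(\mathbf B)\mathbf u$. By (22) and (24), $\|\mathbf u\|_E\le C\|b\|+C\varepsilon\|\mathbf u\|_E$. For small $\varepsilon$, therefore,

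$$C^{-1}\|\mathbf u\|_E\le\|b\|\le C\|\mathbf u\|_E.\tag{25}$$

**Step 3: the error equation.** Take $\vartheta_j=\mathbf\Theta/\varepsilon+\psi_j$ and $z_j=\mathbf Z(\tau,y,\vartheta_j)+w_j$. Define $\mathbf u$ by

$$\dot z=F[z],\qquad\dot\psi=\operatorname{Op}(\Gamma)\mathbf u,\qquad\psi(0)=0.$$

This is a real ODE for $\mathbf u$ in $\ell^2$, Lipschitz on bounded sets.

Work on the maximal subinterval of $[0,T/\varepsilon]$ starting at $0$ on which $\|\mathbf u\|_E\le\varepsilon$. There $\|\dot\psi\|\le C\|\mathbf u\|_E\le C\varepsilon$, so (23) holds with a fixed $C_0$. By the definition of $\mathcal R$,

$$\dot w_j=F[z]_j-F\big((\mathsf S_\alpha\mathbf Z)_\alpha\big)-\dot\psi_j\,\partial_\theta\mathbf Z-\mathcal R,$$

with all profiles evaluated at $(\tau,y,\vartheta_j)$.

Put $n_j=\sum_{\alpha\in\Lambda}(|w_{j+\alpha}|+|\psi_{j+\alpha}-\psi_j|)$, so that $n_j\le C\varepsilon$. We have $\mathsf S_\alpha\mathbf Z=Z(P_j;\vartheta_j+k\cdot\alpha)+O(\varepsilon)$ and

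$$z_{j+\alpha}-\mathsf S_\alpha\mathbf Z=w_{j+\alpha}+Y(P_j;\vartheta_j+k\cdot\alpha)(\psi_{j+\alpha}-\psi_j)+O(\varepsilon n_j).$$

Expand $F$, and use $J(0)Y=\omega\partial_\theta Y$ and (12). The result is

$$\dot{\mathbf u}=\operatorname{Op}(G)\mathbf u+(\mathcal N,0),\qquad\|\mathcal N\|\le C\varepsilon\|\mathbf u\|_E+C\varepsilon^{1+\beta}.\tag{26}$$

**Step 4: the energy estimate.** By (21) and (24)–(26),

$$\dot b=\operatorname{Op}(\mathbf M)b+O\big(\varepsilon\|b\|+\varepsilon^{1+\beta}\big)\quad\text{in }\ell^2.$$

Since $\operatorname{Op}(\mathbf M)$ is skew-adjoint up to $O(\varepsilon)$,

$$\tfrac{d}{dt}\|b\|^2\le C\varepsilon\big(\|b\|^2+\varepsilon^{2\beta}\big).$$

Gronwall's lemma and (25) give $\|\mathbf u\|_E\le C\varepsilon^\beta$. Integrating $\dot\psi$ gives $\|\psi\|\le C\varepsilon^{\beta-1}$. As $\beta>1$, the bound $\|\mathbf u\|_E\le\varepsilon$ is strictly improved for small $\varepsilon$. The solution therefore continues to $T/\varepsilon$, and (6) holds.

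The inequality $\|\psi\|_\infty^2\le2\|\psi\|\,\|\nabla_1\psi\|$ gives (7). By (7),

$$o[z]_j-o_k(Z(P;\cdot))(\Theta/\varepsilon+\Theta_1)\to0$$

uniformly. The mean-zero part of $o_k(Z)$ converges weakly to zero, by integration by parts in $\tau$, because $\partial_\tau\Theta=\omega\ne0$. ∎

## 7. Stable wave trains

### 7.1 Continuation

**Lemma 10.** *Suppose that, at a wave train $Z_*$, the eigenvalue $0$ of $L(0)$ has algebraic multiplicity $q+1$ and $\mathsf h$ has rank $q$. Then $Z_*$ belongs to a smooth family satisfying (H1).*

*Suppose in addition that the system is (1) or (2), that (H2) holds at $Z_*$, and that all nontrivial eigenvalues at $Z_*$ are simple and imaginary. Then (H2) and (H3) hold near $Z_*$.*

*Proof.* Choose smooth real $u_1,\dots,u_q$ with $\mathsf h(u_1,\dots,u_q)=I$. Given $(k,a)$, solve for $(Z,\omega,\mu)$ in

$$F_k(Z)-\omega Z'=\sum_l\mu_lu_l,\qquad\langle h_k(Z)\rangle=a,\qquad\langle(Z-Z_*)\cdot Y_*\rangle=0.$$

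For $s\ge1$, these equations define a $C^1$ map with $Z\in H^{s+1}$ and first component in $H^s$. Its derivative in $(Z,\omega,\mu)$ is Fredholm of index zero.

The derivative is also injective. For a kernel element, applying $\mathsf h$ gives $\dot\mu=0$. So $\dot Z$ lies in the generalized kernel of $L(0)$. On that space $\mathsf h$ has rank $q$ and kernel spanned by $Y_*$. The last two equations force $\dot Z=0$, and then $\dot\omega=0$.

The implicit function theorem now gives a family. By the conservation laws, the differential of $\langle h_k\rangle$ at any $Z$ annihilates $F_k(Z)-\omega Z'$. Hence $\mu=0$. The argument applies at each nearby parameter for every $s$, and repeated differentiation gives smoothness. The multiplicity of $0$ is at least $q+1$ by (9), and it is upper semicontinuous. This proves (H1).

For (1) and (2), we can write $L=-\omega\partial_\theta+\mathcal JH$, with $H$ self-adjoint and $\mathcal J$ skew-adjoint and commuting with $\partial_\theta$. Thus

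$$L\mathcal J=-\mathcal JL^*.\tag{27}$$

For (1), $\mathcal J$ is invertible. For (2), its off-diagonal entries are $e^{i\xi+k\partial_\theta}-1$ and $1-e^{-i\xi-k\partial_\theta}$, so it is injective for all but countably many $\xi$. By (27) and continuity, the spectrum is invariant under $\lambda\mapsto-\bar\lambda$ for every $\xi$.

Condition (H2) is open. By Lemma 5, the small eigenvalues at $\xi=s\eta\ne0$ are $is(c_l+O(s))$ with distinct real $c_l$, uniformly near $Z_*$. They are therefore simple and fixed by the reflection.

Modulo (4), all other nontrivial spectral points lie in a compact set away from the trivial ones. There, simple imaginary eigenvalues remain simple under perturbation, and the reflection keeps them imaginary. ∎

### 7.2 Binary oscillations

Let $T_0=\pi/\omega$ be the half-period in (8). For $k=\pi$, the equation $L(\xi)u=\lambda u$ is an ODE for $(u(\theta),u(\theta+\pi))\in\mathbb C^4$. Let $\mathcal M(\xi)$ be its propagator over $[0,\pi]$ at $\lambda=0$, followed by the exchange of the two components. By Floquet's theorem, $\lambda$ is an eigenvalue of $L(\xi)$ exactly when $e^{\lambda T_0}$ is an eigenvalue of $\mathcal M(\xi)$, with the same algebraic multiplicity.

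The multiplicity of $0$ at $\xi=0$ is therefore at most $4$. Varying the phase, the mean strain, the mean velocity and $A$ shows that it equals $4$ and that $\mathsf h$ has rank $3$.

By Lemma 10, it remains to prove (H2), and to show that $\mathcal M(\xi)$ has four distinct eigenvalues on the unit circle for $\xi\ne0,\pi$.

**Proof of Theorem 2(a).** Rescale time so that $\Phi''(r)=1$. Put

$$\kappa=(1/\Phi'')''(r)=2\Phi'''(r)^2-\Phi''''(r)>0.$$

We first compute the determinant of $\mathcal A=\mathcal A(P,1)$. Write $Z=(R,V)$, $a=(r,v,e)$ and $\Phi'(R)=\sum_m\sigma_me^{im\theta}$. The profile equation gives $im\omega V_m=(1-e^{-imk})\sigma_m$. So (5) reads

$$\partial_\tau(k,r,v,e)=\partial_y(\omega,\,v,\,\sigma_0,\,v\sigma_0+Q),\qquad Q=\sum_{m\ne0}|\sigma_m|^2\frac{\sin mk}{m\omega}.$$

At $k=\pi$ we have $Q=0$ and $\partial_kQ=-A^2/4+O(A^4)$. At $v=0$ it follows that

$$\det\mathcal A=\partial_kQ\,(\partial_r\sigma_0\,\partial_e\omega-\partial_e\sigma_0\,\partial_r\omega).$$

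Equation (8) reads $\ddot\rho=-4\Phi''\rho-\frac23\Phi''''\rho^3+O(\rho^5)$. Put $\mathcal E=e-\Phi(r)=\frac12\Phi''A^2+O(A^4)$. The usual Duffing expansion gives

$$\sigma_0=\Phi'+\frac{\Phi'''}{2\Phi''}\mathcal E+O(\mathcal E^2),\qquad\omega=2\sqrt{\Phi''}+\frac{\Phi''''}{4(\Phi'')^{3/2}}\mathcal E+O(\mathcal E^2),$$

smoothly in $(r,\mathcal E)$. Hence

$$\det\mathcal A=\kappa A^2/16+O(A^4).\tag{28}$$

Normalize $\rho(0)=A$, $\dot\rho(0)=0$. Then $\mathcal M$ is smooth in $(A,\xi)$, including at $A=0$, and $\det\mathcal M=1$. Its eigenvalues $\zeta$, counted with multiplicity, have the following symmetries:

- $\zeta\mapsto1/\zeta$, by the time reversal $(r,p)(\theta)\mapsto(r,-p)(-\theta)$;
- $\zeta\mapsto1/\bar\zeta$, by (27), since $\mathcal J$ is invertible for $\xi\ne0,\pi$;
- $(\xi,\zeta)\mapsto(-\xi,\bar\zeta)$, by complex conjugation;
- $A\mapsto-A$, by a phase shift.

Consequently,

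$$\det(\zeta-\mathcal M)=\zeta^2(x^2-p_1x+p_2),\qquad x=2-\zeta-\zeta^{-1},$$

with $p_1,p_2$ real, smooth, and even in each of $A$ and $\xi$. We need two distinct roots $x$ in $(0,4)$.

At $A=0$ the roots are

$$x_1=2-2\cos\big(\pi\sin\tfrac\xi2\big),\qquad x_2=2-2\cos\big(\pi(1-\cos\tfrac\xi2)\big).$$

They satisfy $0<x_2<x_1<4$ for $0<|\xi|<\pi$. This persists for small $A$ when $\xi$ stays away from $0$ and $\pi$. By (4), it remains only to treat $\xi$ near $0$.

For $A\ne0$, Lemma 5 gives $p_1=O(\xi^2)$ and

$$p_2=\det(1-\mathcal M)=T_0^4\xi^4\det\mathcal A+o(\xi^4).$$

So $\widetilde p_1=p_1/\xi^2$ and $\widetilde p_2=p_2/\xi^4$ are smooth. By (28), evenness and the formulas at $A=0$,

$$\widetilde p_1=\frac{\pi^2}{4}+O(\xi^2+A^2),\qquad\widetilde p_2=\frac{\pi^4}{256}(\xi^2+\kappa A^2)+O\big((\xi^2+A^2)^2\big).$$

Thus $X^2-\widetilde p_1X+\widetilde p_2$ has two distinct positive roots for all small $(A,\xi)\ne(0,0)$. For $\xi\ne0$, this gives the required roots $x=\xi^2X$. At $\xi=0$, the roots are $T_0^2c_1^2$ and $T_0^2c_2^2$, where $\pm c_1,\pm c_2$ are the eigenvalues of $\mathcal A$. This proves (H2).

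Finally, on a component of $\{\Phi''>0\}$ the function $1/\Phi''$ is positive and tends to $+\infty$ at any finite endpoint. It can be concave only if the component is $\mathbb R$ and the function is constant. So a suitable $r$ exists unless $\Phi$ is quadratic. ∎

The sign condition in (a) is the opposite of James's condition for small breathers [16]. The reduction to Hill's equation used next is classical [17].

**Proof of Theorem 2(b).** Now $\Phi''(r_j)=\Phi''(\rho(t))=:c(t)$ is positive, $T_0$-periodic and independent of $j$. Let $2\Delta(s)$ be the trace of the monodromy over $[0,T_0]$ of

$$\ddot x+4s\,c(t)x=0.\tag{29}$$

Split $u$ into its $\pi$-periodic and $\pi$-antiperiodic parts. With $s=\sin^2(\xi/2)$, this gives

$$\det(\zeta-\mathcal M)=\big(\zeta^2-2\Delta(s)\zeta+1\big)\big(\zeta^2+2\Delta(1-s)\zeta+1\big).$$

We use the following standard facts [18, Ch. 2]. The function $\Delta$ is entire of order at most $1/2$, and $\Delta(0)=1$. The zeros of $\Delta+1$, with multiplicity, are the antiperiodic eigenvalues $0<s_1\le s_2\le\cdots$ of (29).

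We claim that $s_1=1<s_2$. Normalize $\rho(0)=0<\dot\rho(0)$. Since $c$ is even, the antiperiodic problem splits into a Neumann–Dirichlet and a Dirichlet–Neumann problem on $[0,T_0/2]$. The positive function $\dot\rho$ is the ground state of the first, with eigenvalue $1$.

Let $x>0$ be the ground state of the second, with eigenvalue $s_*$. The function $\rho$ satisfies the same boundary conditions, and $\ddot\rho=-4\Phi'(\rho)$. Hence

$$0=\int_0^{T_0/2}(\ddot x\rho-x\ddot\rho)\,dt=4\int_0^{T_0/2}x\big(\Phi'(\rho)-s_*\rho\,\Phi''(\rho)\big)\,dt.$$

Our hypothesis forces $s_*>1$, which proves the claim.

By Hadamard's theorem, $\Delta(s)+1=2\prod_l(1-s/s_l)$. So on $[0,1]$ the function $\Delta$ is strictly decreasing and strictly convex, with $\Delta(1)=-1$ and $\Delta'(0)<\Delta'(1)<0$. For $0<s<1$ we obtain

$$|\Delta(s)|<1,\qquad\Delta(s)+\Delta(1-s)<0.$$

The four eigenvalues of $\mathcal M$ are therefore distinct and lie on the unit circle.

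Letting $\xi\to0$ and using Lemma 5, the eigenvalues of $\mathcal A$ are

$$\pm T_0^{-1}\sqrt{|\Delta'(0)|/2},\qquad\pm T_0^{-1}\sqrt{|\Delta'(1)|/2}.$$

They are real and distinct. ∎

### 7.3 Uniform oscillations and uncorrected data

**Proof of Theorem 2(c).** Here $k=0$, and the linearized equation is

$$\ddot u+\big(W''(X)+s(\xi)\big)u=0.$$

Let $T_0(e)$ be the period at energy $e$, and let $2\Delta(s)$ be the trace of the monodromy.

At $s=0$, the solutions $\dot X$ and $\partial_eX$ have Wronskian $1$, and $\partial_eX(t+T_0)=\partial_eX(t)-T_0'\dot X(t)$. Thus $\Delta(0)=1$, and the first part of Lemma 10 applies. Variation of constants gives

$$\Delta'(0)=\tfrac12T_0'(e)\int_0^{T_0}\dot X^2\,dt<0.$$

Choose $s_0$ so that $|\Delta|<1$ on $(0,s_0]$. All nontrivial eigenvalues are then simple and imaginary. The small eigenvalues are

$$\pm iT_0^{-1}\sqrt{2|\Delta'(0)|s(\xi)}\,(1+o(1)),$$

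so Lemma 5 gives (H2). Lemma 10 finishes the proof. ∎

**Proof of Corollary 3.** For $k_*=\pi$, consider the map

$$(a,\theta)\mapsto\big(Z(k_*,a;\theta),\,Z(k_*,a;\theta+\pi)\big)\in\mathbb R^4.$$

Its differential is invertible. Indeed, $a$ is recovered by averaging $h$ over the two sites, and the $\theta$-derivative does not vanish along a nonconstant periodic orbit. For $k_*=0$, the same holds for $(a,\theta)\mapsto Z(0,a;\theta)\in\mathbb R^2$.

Take $\Theta_1(0)=\theta^0$. For $1\le m<N$, the coefficient of $\varepsilon^m$ in $z^\varepsilon_j(0)$ is

$$\partial_aZ\,a_m(0)+Y\,\Theta_{m+1}(0),$$

evaluated at $\theta=k_*\cdot j+\theta^0$, plus an $H^\infty$ function of $y$. That function depends only on earlier choices and on $k_*\cdot j$ modulo $2\pi$.

By invertibility, we can choose $a_m(0),\Theta_{m+1}(0)\in H^\infty$ successively so that all these coefficients vanish. Then $\|z(0)-z^\varepsilon(0)\|\le C\varepsilon^{N-d/2}$. Apply Theorem 1 with $\beta=N-d/2\ge3/2$. ∎

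## 8. Proof of Theorem 4

We may assume $\sigma<1$. Put $\ell=\log(1/\varepsilon)$, and choose $j_0$ within bounded distance of $y_0/\varepsilon$. Let $\theta_0$ be the value of $\Theta/\varepsilon+\Theta_1$ at $t=0$, $j=j_0$. Let $U(t,s)$ be the propagator on $\ell^\infty$ of the linearization about the fixed wave

$$Z\big(P(0,y_0);\,\theta_0+k\cdot(j-j_0)+\omega t\big).$$

Changing $\theta_0$, or translating in space, amounts to a time shift of at most one period. Thus the growth rate $g=\lim t^{-1}\log\|U(t,0)\|$ and the constants below do not depend on $\theta_0$. The unstable eigenvalue gives $g>0$.

By the spectral radius formula, $\|U(t,0)\|\ge e^{gt}$ at multiples of the period, and $\|U(t,s)\|\le C_\eta e^{(g+\eta)(t-s)}$ for $t\ge s$ and every $\eta>0$. Put $C_1=(\beta+2)/g$. After a translation and a bounded time shift, we find a real $u^0$ with $\|u^0\|_\infty\le1$ and a time $t_1=C_1\ell+O(1)$ such that

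$$|(U(t_1,0)u^0)_{j_0}|\ge ce^{gt_1}.\tag{30}$$

Fix $\eta$ with $2\eta C_1<\sigma$, and put $\|u\|_*=\sup_je^{-\eta'|j-j_0|}|u_j|$. Conjugating the finite-range generator by this weight changes it by $O(\eta')$. So for a small fixed $\eta'>0$,

$$\|U(t,s)\|_*\le Ce^{(g+2\eta)(t-s)}.$$

Let $z$ start at the given datum, and let

$$z'(0)=z(0)+\varepsilon^{\beta+1}u^0\mathbf 1_{|j-j_0|\le\ell^2}.$$

For small $\varepsilon$, these data are within $\varepsilon^\beta$ of each other. Suppose that both solutions satisfy the asserted bound up to time $t_1$.

Then $u=\varepsilon^{-\beta-1}(z'-z)$ solves a linear finite-range system with bounded coefficients, so $\|u\|_\infty\le\varepsilon^{-C}$. For $|j-j_0|\le\ell^2$, its coefficients differ from those of $U$ by $O(\varepsilon^\sigma+\varepsilon\ell^4)=O(\varepsilon^\sigma)$. Outside this region the weight is smaller than any power of $\varepsilon$. Duhamel's formula and Gronwall's lemma give

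$$\|u(t_1)-U(t_1,0)u^0\|_*\le C\varepsilon^\sigma t_1e^{(g+2\eta)t_1}=o(e^{gt_1}).$$

By (30), $|z'_{j_0}(t_1)-z_{j_0}(t_1)|\ge c'/\varepsilon$. This contradicts the assumed bound $2\varepsilon^\sigma$. ∎

## References

1. J. Giannoulis, *Interaction of modulated pulses in scalar multidimensional nonlinear lattices*, arXiv preprint, February 2009.
2. G. B. Whitham, *Non-linear dispersive waves*, Proc. Roy. Soc. A 283 (1965).
3. A.-M. Filip, S. Venakides, *Existence and modulation of traveling waves in particle chains*, Comm. Pure Appl. Math. 52 (1999).
4. W. Dreyer, M. Herrmann, A. Mielke, *Micro–macro transition in the atomic chain via Whitham's modulation equation*, Nonlinearity 19 (2006), 471–500.
5. J. Giannoulis, M. Herrmann, A. Mielke, *Continuum descriptions for the dynamics in discrete lattices: derivation and justification*, in Analysis, Modeling and Simulation of Multiscale Problems, Springer, 2006.
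6. W. Dreyer, M. Herrmann, *Numerical experiments on the modulation theory for the nonlinear atomic chain*, Physica D 237 (2008), 255–282.
7. P. Deift, K. T.-R. McLaughlin, *A continuum limit of the Toda lattice*, Mem. Amer. Math. Soc. 131 (1998).
8. B. Kabil, L. M. Rodrigues, *Spectral validation of the Whitham equations for periodic waves of lattice dynamical systems*, arXiv:1504.04982.
9. W.-P. Düll, G. Schneider, *Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation*, J. Nonlinear Sci. 19 (2009).
10. S. Hofbauer, X. Liao, G. Schneider, *Validity of the Whitham approximation for a complex cubic Klein–Gordon equation*, CRC Preprint 2022/64, KIT.
11. T. J. Bridges, A. Kostianko, S. Zelik, *Validity of the hyperbolic Whitham modulation equations in Sobolev spaces*, arXiv:2005.10564.
12. G. Lebeau, *Non linear optic and supercritical wave equation*, Bull. Soc. Roy. Sci. Liège 70 (2001).
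13. A. Doelman, B. Sandstede, A. Scheel, G. Schneider, *The dynamics of modulated wave trains*, Mem. Amer. Math. Soc. 199 (2009).
14. P. Noble, L. M. Rodrigues, *Whitham's modulation equations and stability of periodic wave solutions of the Korteweg–de Vries–Kuramoto–Sivashinsky equation*, Indiana Univ. Math. J. 62 (2013).
15. E. Bukieda, B. de Rijk, *Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations*, arXiv:2607.08401.
16. G. James, *Existence of breathers on FPU lattices*, C. R. Acad. Sci. Paris Sér. I 332 (2001).
17. N. Budinsky, T. Bountis, *Stability of nonlinear modes and chaotic properties of 1D Fermi–Pasta–Ulam lattices*, Physica D 8 (1983).
18. M. S. P. Eastham, *The Spectral Theory of Periodic Differential Equations*, Scottish Academic Press, 1973.
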